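# Pathwise uniqueness for oblique reflection in the quadrant: a necessary and sufficient condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for strong existence and pathwise uniqueness of semimartingale reflecting Brownian motion in the quadrant. It covers every admissible reflection matrix and every nondegenerate covariance, including the critical cases. If the process does not return to the corner, the condition is an explicit inequality. If it does, the condition is that a principal eigenvalue be at most one. This treats both regimes left open by Bass and Burdzy. We also prove that pathwise uniqueness can fail for Lépingle's oblique Bessel equation.

## 1. Results

Let $S=[0,\infty)^2$, with faces $F_i=\{x\in S:x_i=0\}$. Let $B$ be a planar Brownian motion with unit variances and correlation $\rho\in(-1,1)$. For $\varepsilon\ge0$ consider

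$$X_t=x+B_t+RL_t\in S,\qquad R=\begin{pmatrix}1&r_1\\ r_2&1\end{pmatrix}.\tag{1}$$

* If $\varepsilon=0$, each $L^i$ is continuous and nondecreasing, starts at $0$, and increases only when $X\in F_i$. This is reflecting Brownian motion.
* If $\varepsilon>0$, then $L^i_t=\varepsilon\int_0^t ds/X^i_s<\infty$. This is the oblique Bessel process of Lépingle [L], with interaction matrix $\varepsilon R$.

We take $\varepsilon=0$ unless stated otherwise. We always assume $r_1^-r_2^-<1$, where $r^-=\max(-r,0)$. This is the completely-$\mathcal S$ condition, which is necessary for existence. Under it, Taylor and Williams [TW] proved that a weak solution exists and that the law of $(X,L)$ is unique. Consequently solutions have Brownian scaling and the strong Markov property, and strong existence is equivalent to pathwise uniqueness.

Define

$$\xi=\arccos(-\rho),\qquad \theta_i=\arctan\frac{\rho-r_i}{\sin\xi},\qquad \alpha=\frac{\theta_1+\theta_2}{\xi},$$

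$$\beta=|r_1r_2|,\qquad m=\frac{\xi}{\sin\xi}\,|r_1+r_2-2\rho|.$$

The corner is hit at positive times if and only if $\alpha>0$, that is, $r_1+r_2<2\rho$ [VW].

### Previous results

Pathwise uniqueness holds if $\beta<1$ (Harrison and Reiman [HR], Williams [W]) and if $\beta=1$ (Mandelbaum, see [Ba], and Bass and Burdzy [BB2]). For $\beta>1$ there are continuous driving paths with several solutions [Ba, BB2], but this does not decide the Brownian problem.

Bass and Burdzy [BB1] proved that pathwise uniqueness fails if $\rho=0$, $\alpha>0$, $r_1r_2<0$ and $\log\beta>m$. They left open the two remaining regimes with $\beta>1$: the regime $\alpha\le0$, and the regime $\alpha>0$, $\log\beta\le m$. For a related equation with degenerate noise, see [CD, Wa].

For $\varepsilon>0$ and $r_1r_2<0$, Lépingle [L] proved strong existence and uniqueness in $S\setminus\{0\}$, under conditions that keep the process away from the corner.

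### New results

When $\alpha\le0$, only the solution started at the corner is in question.

**Theorem 1.** *Let $\alpha\le0$ and $x=0$. Pathwise uniqueness holds if and only if*
$$\log\beta\le m.$$
*When it holds, (1) has exactly one solution, adapted or not, for almost every Brownian path. When it fails, there is no strong solution.*

Now let $\alpha>0$. If $r_1r_2\ge0$ then $\beta<1$, so assume $r_1r_2<0$. Then $\alpha<1$, because $r_i>0$ implies $\theta_i<\xi-\pi/2$.

Let $X$ be a weak solution from $x$. Let $Y$ be the solution from $y\neq0$ with the same $B$, which is uniquely determined up to its hitting time $\zeta_Y$ of the corner. Write $P_{x,y}$ for their joint law, and set

$$Kf(y)=E_{0,y}f(X_{\zeta_Y}),\qquad Kf(0)=0,\qquad 
\lambda=\lim_{n\to\infty}\Big(\sup_{|y|=1}\big(K^n|\cdot|^\alpha\big)(y)\Big)^{1/n}.$$

By scaling, $K$ preserves homogeneity of degree $\alpha$, so it acts on functions of a single angle.

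**Theorem 2.** *Let $\alpha>0$ and $r_1r_2<0$. From any starting point, pathwise uniqueness holds if and only if $\lambda\le1$. Moreover:*

*(a) If $\log\beta\ge m$, then $\lambda=\infty$.*

*(b) If $\log\beta<m$, then $K$ is compact on the continuous $\alpha$-homogeneous functions, and $\lambda$ is its principal eigenvalue. In this region $\lambda$ is continuous in $(\rho,r_1,r_2)$.*

*(c) If $\beta\le1$, then $\lambda<1$.*

**Theorem 3.** *Suppose $\alpha>0$, $r_1r_2<0$ and $\lambda>1$. Then pathwise uniqueness fails, from every starting point, for all parameters $(\rho',r_1',r_2',\varepsilon)$ with $\varepsilon\geq0$ that are close enough to $(\rho,r_1,r_2,0)$.*

We have no closed formula for $\lambda$. The theorems do show that, for $\alpha>0$, neither previously known boundary is the true one. Uniqueness holds in a neighbourhood of $\{\beta=1\}$ and fails in a neighbourhood of $\{\log\beta=m\}$.

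Here are three explicit consequences.

* Pathwise uniqueness holds whenever $r_1,r_2\ge0$, since for $\alpha\le0$ we have $\log\beta\le r_1+r_2-2\le m$.
* In the skew-symmetric case $r_1+r_2=2\rho$, a strong solution from the corner exists exactly when $|r_1r_2|\le1$.
* Since $\log 6>\pi/2$, pathwise uniqueness fails for $\rho=0$ and all small $\varepsilon>0$ in Lépingle's system
$$dX^1=dB^1+\varepsilon\Big(\frac1{X^1}-\frac3{X^2}\Big)dt,\qquad dX^2=dB^2+\varepsilon\Big(\frac2{X^1}+\frac1{X^2}\Big)dt.$$

Our starting point is the mechanism used in [BB1] and [CD]. A round trip between the faces multiplies a small difference between two solutions by $\beta$. Along a path that does not return to the corner, it increases the logarithm of the radius by $m$ on average. When $\alpha>0$ there is a second mechanism: the two solutions can take turns visiting the corner. The operator $K$ measures this effect.

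## 2. Preliminaries

Throughout, $\{i,j\}=\{1,2\}$ when these letters index coordinates. The columns of $R$ are $v_1=(1,r_2)$ and $v_2=(r_1,1)$. A *path solution* solves (1) for a given driving function, with no adaptedness required. For two solutions with the same driver we write $D=Y-X$. Hitting times of the corner are denoted by $\zeta$, $\zeta_X$, $\zeta_Y$.

### Deterministic facts

The first lemma is a version of the oscillation inequality of [BEK].

**Lemma 1.** *Let $\varepsilon\ge0$. For a path solution with driver $f$,*
$$|L_t-L_s|\le C\Big(\max_i\sup_{s\le u\le t}(f^i_s-f^i_u)+\sqrt{\varepsilon(t-s)}\Big).$$
*The driver may have jumps, provided $L$ is continuous.*

*Proof.* Call the first term in parentheses $\omega$, and let $a>0$. If $u\in[s,t]$ and $X^i_u\le a$, the equation gives
$$L^i_u-L^i_s\le a+\omega+r_i^-(L^j_t-L^j_s).$$
After the last such $u$, or on all of $[s,t]$ if there is none, $L^i$ gains at most $\varepsilon(t-s)/a$. Optimize over $a$ and use $r_1^-r_2^-<1$. ∎

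The vector $w=(1+r_2^-,1+r_1^-)$ satisfies $w\cdot v_i>0$. Hence, for every $\varepsilon\ge0$,
$$w\cdot X_t\ge w\cdot B_t.\tag{2}$$
So the exit time from the ball of radius $r$, divided by $r^2$, is tight uniformly in the starting point.

Let $\varepsilon=0$. Uniform limits of path solutions are path solutions. By Lemma 1, a compact set of drivers and starting points therefore has a compact set of solutions. In particular, the suprema over path solutions used below are upper semicontinuous in the data, hence measurable.

Away from the corner, a solution is obtained by alternating one-dimensional reflections. It is thus unique up to $\zeta$, and depends continuously on the data on compact subintervals of $[0,\zeta)$.

Put $\Pi_i d=d-d_iv_i$. Suppose neither $X$ nor $Y$ touches $F_j$ during $[s,t]$. Their $i$-th regulators then gain
$$(\mu-X^i_s)^+\quad\text{and}\quad(\mu-Y^i_s)^+,\qquad \mu=\sup_{s\le u\le t}(B^i_s-B^i_u).\tag{3}$$
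This gives the **one-face rule**: $D_t$ lies on the segment $[D_s,\Pi_iD_s]$, and $D_t=\Pi_iD_s$ if the regulator of $X$ has gained at least $|D^i_s|$.

The next lemma gives Mandelbaum's uniqueness result [Ba] in the form we need.

**Lemma 2.** *If $-1\le r_1r_2<0$, there is a norm $N$ such that $N(D_t)$ is nonincreasing for any two path solutions.*

*Proof.* Let $u=R^{-1}D$. Then $D^i=u^i+r_iu^j$ and $D^i\,du^i\le0$. Put $a_1=|u^1|$, $a_2=|r_1u^2|$ and $N(D)=\max(a_1,a_2)$.

Where $a_i>a_j$ we have $D^iu^i>0$, so $da_i\le0$. Where $a_1=a_2>0$, we have $D^iu^i>0$ for at least one $i$. On that set $da_1=da_2$, since these are continuous functions of finite variation. The set $\{N(D)=0\}$ carries no variation of $N(D)$. Thus $dN(D)\le0$. ∎

### Polar coordinates

The map $x\mapsto (x_1-\rho x_2)/\sin\xi+\mathrm{i}x_2$ makes $B$ standard and sends $S$ to a wedge of angle $\xi$. From now on $|x|$ and $\theta$ denote polar coordinates in this wedge. The face $F_2$, the diagonal, and $F_1$ correspond to $\theta=0$, $\xi/2$ and $\xi$.

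We use the usual skew product. In the clock $\int dt/|X_t|^2$, which tends to infinity at $\zeta$, the angle is a reflected Brownian motion on $[0,\xi]$. Its regulators are $dl^i=dL^i/|X|$. In this clock $\log|X|$ is a Brownian motion minus $l^2\tan\theta_1+l^1\tan\theta_2$.

The function
$$f_s(x)=|x|^s\cos(s\theta-\theta_1)$$
is harmonic, and its derivative along $v_2$ vanishes on $F_2$. Its mirror image $|x|^s\cos(s(\xi-\theta)-\theta_2)$ has the corresponding property on $F_1$. Both are comparable to $|x|^s$ when $s$ lies in
$$J=\{s:|s\xi-\theta_1|<\pi/2,\ |s\xi-\theta_2|<\pi/2\}.$$
This open interval contains $0$ and $\alpha$.

For $\alpha>0$, the Varadhan–Williams function $h=f_\alpha$ satisfies both boundary conditions. So $h(X_{t\wedge\zeta})$ is a martingale. Together with (2), this gives $\zeta<\infty$ and
$$P_x\big(h(X)\text{ reaches }a\text{ before }\zeta\big)=h(x)/a,\qquad h(x)\le a.\tag{4}$$
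By (2) and (4), $\zeta\to0$ in probability as $x\to0$.

For $\alpha>0$, let $P^\uparrow$ be the law of $(X,B)$ under the Doob transform by $h$ of the process killed at $\zeta$. For $\alpha\le0$, put $P^\uparrow=P$. In both cases $\zeta=\infty$ under $P^\uparrow$.

### A random walk bound

**Lemma 3.** *Let $V$ be a random walk with nonconstant steps, started at $v\ge0$, and let $T$ be its first time below $0$. For $g\ge0$,*
$$E\sum_{k<T}g(V_k)\le C\sum_{n\ge0}(1+n)\sup_{[n,n+1]}g,$$
*with $C$ independent of $v$.*

*Proof.* Split a path ending in $[n,n+1]$ at its first minimum, which lies in one of $n+1$ unit intervals. Sum over the lengths of the two pieces. The first is counted by the strict descending ladder renewal measure. The second, after time reversal, is counted by the weak ascending one. Both renewal measures are uniformly bounded on intervals of length two. ∎

## 3. Round trips

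In this section $r_1r_2\ne0$. A *block* runs $X$ until it hits $F_2$, then $F_1$, then the diagonal. For a block started at radius one and ending at time $\tau$, put
$$A=\log|X_\tau|,\qquad b=1+\sup_{t\le\tau}|B_t|.$$

Call a vector $d$ *vertical* if $d_1=0$, and define
$$\|d\|=|d_2|+\max(|r_2|,1/|r_1|)\,|d_1|.$$
We have
$$\Pi_1\Pi_2d=(0,\,r_1r_2d_2-r_2d_1),\qquad \Pi_1\Pi_2\Pi_1d=(0,\,r_1r_2(d_2-r_2d_1)).$$
Both maps have norm at most $\beta$, and both multiply vertical vectors by $r_1r_2$.

**Lemma 4.** *(i) For $s\in J$, $E\sup_{t\le\tau}|X_t|^s$ is bounded uniformly in the initial angle. For $s\in J$ with $s>0$, so are $E\tau^{s/2}$ and $Eb^s$.*

*(ii) For a block started on the diagonal and $s\in J$,*
$$Ee^{sA}=M(s):=\frac{\cos\theta_1\cos\theta_2}{\cos(s\xi-\theta_1)\cos(s\xi-\theta_2)}.$$

*(iii) Such a block has a functional $\chi$, with $0<\chi\le\inf_{t\le\tau}|X_t|$ and $P(\chi<\delta)\le C\delta^\kappa$ for some $\kappa>0$, with the following property. For every path solution $Y$ with $\|D_0\|\le\chi$,*
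$$\sup_{t\le\tau}\|D_t\|\le C\|D_0\|,\qquad D_\tau\text{ is vertical},\qquad \|D_\tau\|\le\beta\|D_0\|.$$
*The last inequality is an equality if $D_0$ is vertical.*

*Proof.* (i) During each of the three stages only one regulator acts. So $f_s(X)$, or its mirror image, is a positive local martingale. Apply the maximal inequality with an exponent $(1+\eta)s\in J$. This bounds $E\sup|X|^s$ over one stage, and the strong Markov property gives the bound over the block.

The duration of the block in the angular clock has all moments. Hölder's inequality then bounds $E\tau^{s/2}$, and the Burkholder–Davis–Gundy inequality bounds $Eb^s$.

(ii) By (i), these local martingales are uniformly integrable. The radius ratio in a passage from $F_2$ to $F_1$ therefore has $s$-th moment $\cos\theta_1/\cos(s\xi-\theta_1)$. The reverse passage is symmetric. By scaling, the third and first stages together contribute the same factor as one passage from $F_1$ to $F_2$.

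(iii) Let $t_1$ be the last visit to the diagonal before the first hit of $F_2$. Let $t_2$ be the last visit to the diagonal before the subsequent hit of $F_1$. On $[0,t_1]$, $[t_1,t_2]$ and $[t_2,\tau]$, the path avoids $F_2$, $F_1$ and $F_2$ respectively.

Let $a$ be the minimum of $1$, the three angular distances to the avoided faces, the gain of $l^2$ on the second interval, and the gain of $l^1$ on the third. By gambler's ruin, each distance is less than $\delta$ with probability $O(\delta)$. The two gains are exponential variables. Put
$$\chi=c\,a\inf_{t\le\tau}|X_t|$$
with $c$ small. The tail bound follows from (i) with a negative $s$.

Suppose $\|D_0\|\le\chi$. Until $Y$ touches an avoided face, the one-face rule gives $\|D\|\le C\|D_0\|$. For small $c$, this shows that $Y$ never touches one, and that the projections on the last two intervals are complete. Hence $D_\tau=\Pi_1\Pi_2D_{t_1}$ with $D_{t_1}\in[D_0,\Pi_1D_0]$, which proves the claims. ∎

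For $X_0\ne0$, let $\tau_0$ be the first visit to the diagonal, and let $\tau_1<\tau_2<\cdots$ be the ends of the successive blocks. Equivalently, the *block ends* are the first visits to the diagonal after the passages from $F_2$ to $F_1$. They increase to $\zeta$. Put $Z_k=\log|X_{\tau_k}|$.

The rescaled blocks are i.i.d., and we denote their functionals by $A_k,b_k,\chi_k$. If $\alpha>0$, they are also i.i.d. under $P^\uparrow$, with law tilted by $e^{\alpha A}$; note that $M(\alpha)=1$. Differentiating $M$ at $\max(\alpha,0)$ gives, in all cases,
$$E^\uparrow A=m.$$
By Hölder's inequality, under $P^\uparrow$ the variable $b$ still has a finite moment of positive order, and $\chi$ still has a polynomial tail at $0$. We decrease $\kappa$ so that it serves for both laws.

Let $G(q)$ be the supremum of $\|D_\tau\|/|X_\tau|$ over all path solutions $Y$ on a rescaled block with $\|D_0\|\le q$. It is nondecreasing in $q$. The Markov chain
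$$Q_k=G_k(Q_{k-1})$$
therefore bounds $\|D_{\tau_k}\|/|X_{\tau_k}|$ simultaneously for all path solutions for which it does so at $k=0$. Lemmas 1 and 4 give
$$G(q)\le e^{-A}(q+Cb),\qquad G(q)\le\beta e^{-A}q\quad\text{if }q\le\chi.\tag{5}$$
We also have
$$P^\uparrow(G(H)\le\delta)>0\qquad\text{for all }H,\delta>0.\tag{6}$$

To see (6), let $X$ first reach the diagonal at a radius at least $\Lambda$ without touching the boundary. This has positive probability. During this time both coordinates of $B$ are bounded below by a constant, so $\|D\|\le H+C$ by Lemma 1. What remains is a fresh block with initial ratio at most $(H+C)/\Lambda$. Take $\Lambda$ large and use (5).

**Lemma 5.** *Suppose $m>0$ and $Q_0<\infty$ is given.*

*(i) If $\log\beta<m$, then for every small $s>0$ there are $C$ and $\gamma<1$ with $E^\uparrow Q_k^s\le C\gamma^kQ_0^s$.*

*(ii) If $\log\beta\le m$, then $n^{-1}\sum_{k\le n}P^\uparrow(Q_k>\delta)\to0$ for every $\delta>0$.*

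*Proof.* For small $s$ we have $E^\uparrow e^{-sA}<1$. Whatever the value of $\beta$, the first bound in (5) therefore gives
$$\limsup_k E^\uparrow Q_k^s\le C,\quad\text{with $C$ independent of $Q_0$}.\tag{7}$$

(i) For small $s<\kappa/2$, we have $\gamma_0:=\max(1,\beta^s)E^\uparrow e^{-sA}<1$. By (5) and Cauchy–Schwarz,
$$E^\uparrow G(q)^s\le\gamma_0q^s+C\min(q,1)^{\kappa/2}.$$
Thus $E^\uparrow G(q)^s\le\gamma_1q^s$ outside some interval $[\delta,H]$, with $\gamma_1<1$.

Put $f(q)=\min((q/\delta)^s,1)+\eta q^s$. On $[\delta,H]$, (6) shows that the first term decreases in expectation by a fixed amount. Choose $\eta>0$ so small that the second term offsets at most half of this. Checking the three ranges of $q$ gives $E^\uparrow f(G(q))\le\gamma f(q)$ for some $\gamma<1$. Since $f(q)\asymp q^s$, (i) follows.

(ii) We may assume $\log\beta=m$ and $\delta\le1$. Consider the centered walk $V_k=v+\sum_{n\le k}(A_n-m)$. Let $T$ be the first $k\geq1$ with $V_k<0$ or $\chi_k<e^{-V_{k-1}}$. If $Q_0\le\delta e^{-v}$, then $Q_k\le\delta e^{-V_k}\le\delta$ for $k<T$.

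If $E^\uparrow T<\infty$, then Wald's identity, Cauchy–Schwarz and Lemma 3 give
$$v=E^\uparrow V_T\le E^\uparrow\sum_{k=1}^T\big(V_{k-1}+|A_k-m|\big)1_{\{\chi_k<e^{-V_{k-1}}\}}\le C\sum_n(1+n)^2e^{-\kappa n/2}.$$
The right side does not depend on $v$. So we can fix $v$ with $E^\uparrow T=\infty$.

By (6), each visit of $Q$ to $(\delta,H]$ is followed, with probability bounded below, by a step into $[0,\delta e^{-v}]$. The gaps between such visits therefore dominate, conditionally on the past, a fixed law with infinite mean. Hence these visits have density zero almost surely. Now use (7) and let $H\to\infty$. ∎

## 4. Proof of Theorem 1

### Uniqueness when $\log\beta\le m$

Path solutions are unique if $\beta<1$ [HR, W], and also if $r_1r_2=-1$ by Lemma 2. This covers $r_1r_2=0$. It also covers $\alpha=0$, where $m=0$ and $|r_1+r_2|<2$. So assume $\alpha<0$ and $r_1r_2\neq0$.

Let $X$ be a weak solution from $0$. Let $T_u$ be the first block end at which $\log|X|\ge u$. Let $q_u$ be the supremum of $\|D_{T_u}\|/|X_{T_u}|$ over all path solutions $Y$ from $0$. It is finite by Lemma 1. By scaling, its law does not depend on $u$.

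Start the blocks at $\tau_0=T_0$, with $Q_0=q_0$. For $k\ge1$, the set of $u$ with $T_u=\tau_k$ has length at most $A_k^+$, and $q_u\le Q_k$ on it. On the event $\{Z_n\ge mn/2\}$, whose probability tends to one,
$$\int_0^{mn/2}1_{\{q_u>\delta\}}\,du\le Z_0+\sum_{k=1}^nA_k^+1_{\{Q_k>\delta\}}.$$
The right side is $o(n)$ in probability, by Lemma 5(ii) and Cauchy–Schwarz. The left side is at most $mn/2$ and has mean $(mn/2)P(q_0>\delta)$. Thus $q_u=0$ almost surely for each $u$.

So every path solution agrees with $X$ at $T_u$. It agrees from then on, because $X$ does not return to the corner. By scaling, $T_u\downarrow0$ as $u\to-\infty$. This proves uniqueness among all path solutions.

### Nonuniqueness when $\log\beta>m$

For $u\in[1,2]$, let $X^{(u)}$ be the solution from $(0,u)$, all driven by the same $B$. Suppose pathwise uniqueness holds from $0$. Then, for fixed $u$ and $T$,
$$e^{-\ell}\sup_{t\le Te^{2\ell}}\|X^{(u)}_t-X^{(1)}_t\|\to0\quad\text{in probability as }\ell\to\infty.\tag{8}$$
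Indeed, the rescaled pairs are tight by Lemma 1. Every limit is a pair of solutions from $0$, driven by one Brownian motion in their joint filtration.

Cut $X^{(u)}$ into blocks. Let $n_u$ be the first $k$ with $Z_k>\ell$, and put
$$\delta_u=\delta e^\ell\beta^{-n_u},\qquad 0<\delta\le1.$$
Call $u$ *good* if the following hold:

1. $\beta^{k-1}\delta_u\le\chi_ke^{Z_{k-1}}$ for $1\le k\le n_u$;
2. $\delta_u$ is less than $1$ and less than the minimum of the second coordinate of $X^{(u)}$ on $[0,\tau_0]$;
3. $\tau_{n_u}\le Te^{2\ell}$.

If $u$ is good and $|u'-u|\le\delta_u$, the difference of the two solutions is constant up to $\tau_0$. Lemma 4(iii) then gives
$$\|X^{(u')}_{\tau_{n_u}}-X^{(u)}_{\tau_{n_u}}\|=\beta^{n_u}|u'-u|.\tag{9}$$

We claim that, for small $\delta$ and large $T$, each $u$ is good with probability at least $3/4$ when $\ell$ is large.

Let $n(v)$ be the first passage time of $A_1+\dots+A_n$ above $v$, and choose $m<m'<\log\beta$. The exponential maximal inequality gives $P(n(v)\le v/m')\le e^{-cv}$. Therefore
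$$g_\delta(v):=P\big(\chi_1<\delta e^v\beta^{-n(v)}\big)\le C\min\big(e^{-c'v},(\delta e^v)^\kappa\big).$$
By the Markov property, condition 1 fails with probability at most $E\sum_{k<n_u}g_\delta(\ell-Z_k)$. By Lemma 3, this tends to zero with $\delta$, uniformly in $\ell$ and $u$.

The passage time bound also shows that $\delta_u\to0$ in probability as $\ell\to\infty$. This handles condition 2.

For condition 3, run to radius $\Lambda e^\ell$ and then run one further block. Its end is one of the $\tau_k$. By Lemma 4(i), its final radius exceeds $e^\ell$ with high probability when $\Lambda$ is large. By (2) and Lemma 4(i), the total time divided by $e^{2\ell}$ is tight. This proves the claim.

Let $U$ be the random set of good $u$ for which the expression in (8) is at most $\delta/100$. Its expected Lebesgue measure is at least $1/2$ for large $\ell$. But (9) shows that
$$u,u'\in U,\quad |u-u'|\le\delta_u\quad\Longrightarrow\quad|u-u'|\le\delta_u/50.$$
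By Vitali's covering lemma, $U$ is covered by intervals with centres $u\in U$ and radii $\delta_u$, whose concentric fifths are disjoint. These radii sum to at most $5$. Hence $U$ always has measure at most $1/5$, a contradiction. ∎

## 5. The operator $K$

From now on $\alpha>0$ and $r_1r_2<0$. "Excursion" means an excursion from the corner. By the occupation formula and scaling, the solution from $0$ is almost surely in the interior of $S$ at each fixed positive time.

### Two general lemmas

**Lemma 6.** *Let $x,y\ne0$ be distinct. Let $\Gamma$ be a nonempty open cone in the interior of $S$, and let $\eta>0$. Then*
$$E_{x',y'}\big[h(X_{\zeta_Y});\ \zeta_Y<\zeta_X,\ X_{\zeta_Y}\in\Gamma,\ |X_{\zeta_Y}|<\eta\big]$$
*is bounded below by a positive constant for $(x',y')$ near $(x,y)$. Without the restrictions involving $\Gamma$ and $\eta$, this also holds near $(x,0)$.*

*Proof.* We first choose a deterministic driver. Move the pair into the interior and far from $F_j$, and then push it against $F_i$. This takes $D$ to any chosen point of $[D,\Pi_iD]$, with neither particle visiting the corner.

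At least one of $\Pi_1D$ and $\Pi_2D$ is nonzero, so we can put $D$ on a half-axis. Since $r_1r_2<0$, alternating projections visit the four half-axes in cyclic order. The segments between them sweep out all directions.

Stop very near the line $\mathbb Rv_1$, but not on it, and apply $\Pi_1$. This makes $D$ nonzero and as small as we wish. After at most four further moves, $d=-D$ lies in $\Gamma$ and $|d|<\eta$. Finally, translate the pair through the interior until $Y$ is very close to $0$.

By continuous dependence and the support theorem for Brownian motion, the random pair comes close to this configuration with probability bounded below, for all nearby starting points. From there $Y$ hits the corner quickly with high probability. Meanwhile $X$ stays near $d$, by Lemma 1. This last step also proves the assertion about $(x,0)$. ∎

**Lemma 7.** *Let $X_0=0$. Almost surely, both regulators increase on every initial segment of every excursion. For each $t>0$, the pair $(X_t,B_t)$ has a density on $\mathbb R^4$.*

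*Proof.* Choose $s\in J$ with $s>\alpha$. Starting from level $h=\eta$, the probability of reaching level $a$ before the corner while $L^1$ stays constant is $O(\eta^{s/\alpha})$. This follows from the local martingale $f_s(X)$.

By (4), the expected number of excursions reaching level $\eta$, up to the first one reaching level $a$, is $a/\eta$. Letting $\eta\to0$ shows that $L^1$ increases during that excursion before level $a$ is reached. The same holds for $L^2$, for all rational $a$, and for all later excursions. This proves the first claim.

So almost surely there are rationals $t_1<t_2<t$ in the current excursion such that $X$ touches exactly one face $F_i$ on $[t_1,t_2]$, and exactly the other face on $[t_2,t]$. Fix such rationals and restrict to that event.

A planar Brownian increment and the variable $\mu$ in (3) have a joint density. Hence, given the past at $t_1$, the gain of $L^i$ on $[t_1,t_2]$ has a density. Given the past at $t_2$, the pair $(X_t,L^j_t-L^j_{t_2})$ has a density. So $(X_t,L_t)$ has a density. Since $R$ is invertible, so does $(X_t,B_t)$. ∎

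### The case $\log\beta\ge m$

Let $\mathcal N=\mathbb Rv_1\cup\mathbb Rv_2$.

**Lemma 8.** *(i) If $x,y\ne0$ and $y-x\notin\mathcal N$, then almost surely $D_t\notin\mathcal N$ at all rational $t<\zeta_X\wedge\zeta_Y$. In particular, the particles do not meet before $\zeta_X\wedge\zeta_Y$.*

*(ii) Under $P_{0,y}$, almost surely $D_1\notin\mathcal N$ on $\{1<\zeta_Y\}$.*

*Proof.* With $u=R^{-1}D$, the condition $D\notin\mathcal N$ says that both coordinates of $u$ are nonzero. Take rationals $s<t$ such that each particle touches at most one face on $[s,t]$. By (3), $u^i_t$ has one of the forms
$$u^i_s,\qquad u^i_s-D^i_s=-r_iu^j_s,\qquad \pm\mu+\text{a quantity known at time }s.$$
The variable $\mu$ has no atoms and is independent of the past. So $D_s\notin\mathcal N$ implies $D_t\notin\mathcal N$ almost surely. Any rational interval on which both particles avoid the corner is a finite union of such intervals. This proves (i).

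For (ii), let $g$ be the last zero of $X$ before time $1$. Since $D_g\ne0$, some $u^j$ is nonzero on an interval $(g,g')$. Suppose $u^i$ vanished throughout this interval. The $i$-th regulators of the two particles would then have equal increments, which are not all zero by Lemma 7. At a point of increase, $D^i=0$. This contradicts $D^i=r_iu^j\ne0$.

Thus $D_s\notin\mathcal N$ for some rational $s\in(g,1)$, and the argument for (i) applies. ∎

**Lemma 9.** *Suppose $\log\beta\ge m$, $x,y\ne0$ and $y-x\notin\mathcal N$. Then*
$$E_{x,y}\big[h(X_{\zeta_Y});\ \zeta_Y<\zeta_X\big]=h(x).$$

*Proof.* We must show that $\zeta_Y<\infty$ almost surely when $(X,B)$ has law $P^\uparrow$. By Lemma 8 and Lévy's zero–one law at integer times, it suffices to bound this probability below, uniformly over the stated starting points.

Let $q_t=\|D_t\|/|X_t|$. If $q_0$ lies in a fixed interval $[\delta,H]$, the lower bound follows from Lemma 6, scaling and compactness. If $q_0>H$ and $H$ is large, (7) shows that with probability at least $1/2$, either $q$ reaches $H$ or $Y$ hits the corner.

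Suppose $q_0<\delta$, and stop if $q$ reaches $\delta$ or $Y$ hits the corner. Call block $k$ *bad* if $\chi_k<q_{\tau_{k-1}}$. The first block is bad with probability at most $C\delta^\kappa$. If it is not bad, then $D_{\tau_1}$ is vertical, and it is nonzero by Lemma 8.

From then until a bad block occurs, $V_k=\log(\delta/q_{\tau_k})$ follows a random walk with steps $A_k-\log\beta$. Their mean is nonpositive, so this walk eventually goes below zero. By Lemma 3, the probability of a bad block before then is at most
$$C\delta^\kappa\sum_n(1+n)e^{-\kappa n}.$$
For small $\delta$ we therefore stop with probability at least $1/2$. The strong Markov property gives the required lower bound. ∎

**Proof of Theorem 2(a).** Put $c_*=\inf_{y\ne0}Kh(y)/h(y)$. For $(x,y)$ as in Lemma 9, split according to which particle hits the corner first. Applying Lemma 9 to each particle gives
$$E_{x,y}h(X_{\zeta_Y})=h(x)+E_{x,y}\big[Kh(Y_{\zeta_X});\ \zeta_X<\zeta_Y\big]\ge h(x)+c_*h(y).$$
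By Lemma 8(ii), we may apply this at time $1$ under $P_{0,y}$. Since $h(Y_{t\wedge\zeta_Y})$ is a martingale,
$$Kh(y)\ge E_{0,y}[h(X_1);\ 1<\zeta_Y]+c_*h(y).$$
The first term is bounded below uniformly in $|y|=1$, because $\zeta_Y>1$ whenever $\sup_{t\le1}|B_t|$ is small. Hence $c_*\ge c+c_*$ for some $c>0$. Therefore
$$Kh(y)=\infty\quad\text{for all }y\ne0,\tag{10}$$
and $\lambda=\infty$. ∎

### The case $\log\beta<m$

**Lemma 10.** *If $\log\beta<m$, there is $p>\alpha$ such that*
$$\sup_{|y|=1}E_{0,y}\sup_{t\le\zeta_Y}|D_t|^p<\infty.$$
*The exponent and the bound can be chosen locally uniformly in $(\rho,r_1,r_2)$.*

*Proof.* Cut the blocks along $Y$, and take $Q_0=\|D_{\tau_0}\|/|Y_{\tau_0}|$. By Lemmas 1 and 4, the oscillation $I_k$ of $D$ on block $k$ satisfies
$$I_k\le Ce^{Z_{k-1}}\big(\min(Q_{k-1},1)+b_k1_{\{\chi_k<Q_{k-1}\}}\big).$$
Fix $p_0\in J\cap(\alpha,1)$. For a sufficiently small $s>0$ and all $p\in(\alpha,p_0]$, Hölder's inequality gives
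$$EI_{k+1}^p\le CE\big[e^{pZ_k}Q_k^{s/2}\big].$$
Condition on the past at $\tau_0$. Changing measure, and then using Cauchy–Schwarz and Lemma 5(i), we get
$$E\big[e^{p(Z_k-Z_0)}Q_k^{s/2}\big]=E^\uparrow\big[e^{(p-\alpha)(Z_k-Z_0)}Q_k^{s/2}\big]\le C\big(\gamma M(2p-\alpha)\big)^{k/2}Q_0^{s/2}.$$
Choose $p$ so close to $\alpha$ that $\gamma M(2p-\alpha)<1$.

Both $e^{pZ_0}Q_0^{s/2}$ and $\sup_{t\le\tau_0}|D_t|^p$ are at most $C(1+\sup_{t\le\tau_0}|B_t|)^p$. This has bounded mean by Lemma 4(i). Since $p<1$, summing over $k$ proves the bound.

The constants in Lemmas 1 and 4, and the lower bound constructed for (6), are locally uniform in the parameters. The choices of $s$ and $p$ involve only strict inequalities for the continuous function $M$. This gives local uniformity, both in Lemma 5(i) and here. ∎

Let $\mathcal H$ be the space of continuous $\alpha$-homogeneous functions on $S$, with the supremum norm on the arc $|y|=1$.

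**Lemma 11.** *If $\log\beta<m$, then $K$ is compact on $\mathcal H$. There is $\varphi\in\mathcal H$, positive off $0$, with $K\varphi=\lambda\varphi$. If $\beta\le1$, then $\lambda<1$.*

*Proof.* We compare the laws of $X_{\zeta_Y}$ for nearby starting points $y$ and $y'$.

Suppose $y$ is interior. For small $t$, with probability close to one, $Y$ has not touched the boundary and $(X_t,Y_t)=(X_t,y+B_t)$. This holds uniformly near $y$. By Lemma 7 and continuity of translation in $L^1$, the law of $(X_t,y+B_t)$ is continuous in $y$ in total variation. By the Markov property, so is the law of $X_{\zeta_Y}$.

Suppose $y\in F_i\setminus\{0\}$, and take $y'=y+\delta v_i$. Since $\Pi_iv_i=0$, the one-face rule shows that the solutions from $y$ and $y'$ merge before touching $F_j$, with probability tending to one as $\delta\downarrow0$. The two laws are again close in total variation. The directions of these points $y'$ fill a neighbourhood of that of $y$ in the arc.

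Together with the uniform integrability from Lemma 10, this shows that $\{Kf:\|f\|_{\mathcal H}\le1\}$ is bounded and equicontinuous on the arc. So $K$ is compact.

Under $P_{0,y}$, with positive probability $\zeta_Y>1$ and the particles are distinct and nonzero at time $1$. By Lemma 6, $Kf>0$ on the whole arc whenever $f\ge0$ and $f\neq0$. The Krein–Rutman theorem [KR] states that a compact operator with this property has a strictly positive eigenfunction, whose eigenvalue is the spectral radius. That radius is $\lambda$.

If $\beta\le1$, Lemma 2 gives $N(X_{\zeta_Y})\le N(y)$. By Lemma 6 the inequality is strict with positive probability. Hence $KN^\alpha<N^\alpha$ on the compact arc, and $\lambda<1$. ∎

## 6. Uniqueness when $\lambda\le1$

By Theorem 2(a), $\log\beta<m$. We first show that two solutions cannot separate during an excursion that they begin together.

**Lemma 12.** *Let $X$ be a weak solution from $0$. Almost surely, for every excursion interval $(g,d)$ of $X$, every path solution with the same driver and $Y_g=0$ equals $X$ on $[g,d]$.*

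*Proof.* Consider the first excursion to reach level $h=a$, at the time it does so. Let $q_a$ be the supremum of $\|D\|/|X|$ at this time, over path solutions that vanish at the start of the excursion. By scaling, the law of $q_a$ does not depend on $a$.

Let $a>1$. By (4), an excursion that has reached level $1$ goes on to level $a$ with probability $1/a$, whatever its past. So the part of our excursion before level $1$, together with its driver, has a law independent of $a$. Its continuation has law $P^\uparrow$, stopped at level $a$. We can therefore realize the laws of all the $q_a$ on one path, by following this initial part with an unstopped $P^\uparrow$-path.

Cut this continuation into blocks. By Lemma 1, one finite $Q_0$ serves for all the path solutions in question. By Lemma 5(i), $Q_k\to0$ exponentially fast almost surely. By Borel–Cantelli, $\chi_k\ge k^{-2/\kappa}$ eventually. Lemma 4(iii) now bounds $\|D\|/|X|$ throughout block $k$ by $CQ_{k-1}/\chi_k$, which tends to zero.

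Thus $q_a\to0$ in law, and so $q_a=0$ almost surely. The same holds for all excursions and all rational levels. Use uniqueness away from the corner, and let the level decrease to zero. ∎

Now let $X$ and $Y$ be solutions from $0$ on a common filtered space, with the same Brownian motion. Call an excursion of one particle *separate* if the other particle is not at the corner when it starts. By Lemma 12, every excursion during which the particles differ is separate.

If the other particle visits the corner in the interior of a separate excursion, call its first such visit a *switch time*. The *mark* $z_t$ of a switch time $t$ is the position of the particle that is not at the corner. With $\varphi$ from Lemma 11, put
$$I=E\sum_{t\text{ switch}}e^{-t}\varphi(z_t).$$

**Step 1: $I<\infty$.** For $\eta<1$, let $\sigma_n$ be the successive times at which an excursion of $X$ first reaches level $h=\eta$. By (4) and Lemma 1, such an excursion lasts a further fixed time $t_0>0$ with conditional probability at least $c\eta$. The excursions are disjoint and $\int_0^\infty e^{-t}dt=1$, so
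$$E\sum_ne^{-\sigma_n}\le C/\eta.$$
After $\sigma_n$, stop when either particle is at the corner. The conditional mean of $h(X)$ at that time is at most $\eta$. Every switch time in an excursion of $X$ with $h(z_t)\ge\eta$ is one of these stopping times. As $\varphi\asymp h$, their total contribution to $I$ is bounded independently of $\eta$. Let $\eta\downarrow0$, and argue in the same way for $Y$.

**Step 2: every switch time has a predecessor.** Let $t'$ be a switch time, say with $X_{t'}=0$. Let $t$ be the next zero of $Y$. If $X_t\ne0$, then $t$ is again a switch time, which we call the successor of $t'$.

Conversely, let $t$ be a switch time in an excursion of $X$ that starts at $g$. Then $Y$ does not vanish on $[g,t)$, so $t$ ends an excursion of $Y$ containing $g$. The particles differ at $g$, so this excursion is separate. It contains a zero of $X$, and hence exactly one switch time. Thus every switch time is the successor of exactly one switch time.

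**Step 3: there are no switch times.** Each switch time is the first zero of one of the particles after some rational time. Whether this stopping time is a switch time is determined by the past. After removing repetitions, we can apply the strong Markov property term by term. Step 2 gives
$$I=E\sum_{t\text{ switch}}e^{-t}\,E_{0,z_t}\big[e^{-\zeta_Y}\varphi(X_{\zeta_Y})\big].$$
For every $z\ne0$,
$$E_{0,z}\big[e^{-\zeta_Y}\varphi(X_{\zeta_Y})\big]<\lambda\varphi(z)\le\varphi(z).$$
Since $I$ is finite, almost surely there are no switch times.

Suppose $X$ and $Y$ were not indistinguishable. At some rational time they would be distinct and nonzero with positive probability, and the current excursion of $X$ would then be separate. By Lemma 6, $Y$ would hit the corner inside this excursion with positive probability. That would produce a switch time.

Hence pathwise uniqueness holds from $0$. Solutions from any other point agree until they reach the corner, so it holds from every point. ∎

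## 7. Nonuniqueness when $\lambda>1$

We treat the reflecting and Bessel equations together. Fix parameters $\omega_0=(\rho,r_1,r_2,0)$ with $\alpha>0$ and $r_1r_2<0$. In this section $\alpha$, $h$ and $|\cdot|$ always refer to $\omega_0$. All other parameters are close enough to $\omega_0$ that $r_1'r_2'<0$.

### Dependence on the parameters

**Lemma 13.** *(i) For $\varepsilon>0$, weak solutions of (1) exist from every point, and path solutions are unique until they hit the corner.*

*(ii) If the parameters converge to $\omega_0$ and the starting points converge, then any weak solutions converge in law, jointly with their drivers, to the reflecting solution.*

*(iii) Fix the parameters, with $\varepsilon\ge0$. Add to the driver adapted jumps whose total size tends to zero in probability, and let the starting points converge. Then the solutions are tight, and their limits solve (1). This also holds jointly for two solutions with the same $B$.*

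*Proof.* Tightness and continuity of the limits follow from Lemma 1. The limiting $B$ is Brownian in the joint filtration, because independence of future increments from the past is preserved under weak limits.

If the limiting $\varepsilon$ is zero, the limiting $L^i$ does not increase where $X^i>0$. This proves (iii) for $\varepsilon=0$. Together with [TW], it proves (ii).

For $\varepsilon>0$, Fatou's lemma gives $\int_0^t ds/X^i_s<\infty$ in the limit. Moreover
$$dL^i=\varepsilon\,dt/X^i+dH^i,$$
with $dH^i$ carried by $\{X^i=0\}$. We remove $H$ by the argument of [CL]. Finiteness of the integral and the occupation formula force the local time of $X^i$ at zero to vanish. Tanaka's formula then gives
$$dH^i+r_i1_{\{X^i=0\}}dH^j=0.$$
Away from the corner this says $dH=0$. At the corner it says $R\,dH=0$, and $R$ is invertible. This proves (iii).

For existence in (i), add the bounded drift $\varepsilon R\big((X^i+1/n)^{-1}\big)_{i=1,2}$ to the reflecting equation, by Girsanov's theorem. Include the integrals $\varepsilon\int ds/(X^i+1/n)$ in $L^i$. Lemma 1 and the limit argument above apply unchanged as $n\to\infty$.

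For local uniqueness we change variables as in [L]. While $X^j$ is bounded away from zero, use the coordinates $X^i$ and $X^j-r_jX^i$. Their drift is Lipschitz, apart from the decreasing term $\varepsilon/X^i$ in the first coordinate. Gronwall's lemma applies to the squared difference of two solutions. ∎

So for $\varepsilon>0$ too, the solution $Y$ from $y\ne0$ is a function of $B$ up to $\zeta_Y$. Let $\pi(y)$ be the probability that it reaches $\{|\cdot|\ge1\}$ before the corner. For a pair started from $(0,y)$, put
$$\Xi=\sup_{t\le\zeta_Y}\max(|X_t|,|Y_t|).$$

**Lemma 14.** *Let the parameters $\omega_n$ converge to $\omega_0$.*

*(i) Given $0<p<\alpha<p'$, for all large $n$ we have $\zeta_Y<\infty$ almost surely and*
$$c|y|^{p'}\le\pi(y)\le C|y|^p,\qquad 0<|y|\le1,\tag{11}$$
*with constants independent of $n$.*

*(ii) If $y_n\to y\ne0$, the law of $(X_{\zeta_Y},\Xi)$ from $(0,y_n)$ under $\omega_n$ converges to its law from $(0,y)$ under $\omega_0$.*

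*Proof.* (i) Observe $h(Y)$ each time it doubles or halves. These times are finite by (2). Under $\omega_0$, it doubles with probability $1/3$. Under $\omega_n$, this probability tends to $1/3$ uniformly in the starting point. This follows from scaling, compactness of $\{h=1\}$ and Lemma 13(ii), since the limiting martingale crosses a level as soon as it hits it.

The quantity $(2^t+2\cdot2^{-t})/3$ is less than one for $0<t<1$, and greater than one for $t>1$. So for large $n$, along the observation times, $h^{p/\alpha}$ is a supermartingale and $h^{p'/\alpha}$ is a submartingale.

The supermartingale gives the upper bound in (11). It also converges, necessarily to zero. Stopping the submartingale when $h\ge1$ then gives the lower bound. The upper bound, scaling and (2) imply $\zeta_Y<\infty$.

(ii) By Lemma 13(ii), we may assume that $X$ and its driver converge almost surely, locally uniformly. By Lemma 1 and local uniqueness, the solutions $Y$ converge uniformly on compact intervals before the limiting hitting time.

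By (2) and (11), the time needed to hit the corner from radius $\eta$ tends to zero in probability as $\eta\to0$, uniformly in large $n$. So the hitting times converge in probability. Lemma 1 now gives the assertion. ∎

### Proof of Theorem 3

Assume $\lambda>1$ at $\omega_0$. Suppose that pathwise uniqueness from $0$ holds along some sequence $\omega_n\to\omega_0$. The constant sequence is allowed. For each $\omega_n$, strong solutions then exist from every point and have Brownian scaling.

**Step 1: a growth inequality.** At $\omega_0$ there is $\varphi\in\mathcal H$, positive off $0$, with $K\varphi>\varphi$ on the unit arc. We take $h$ if (10) holds, and the eigenfunction of Lemma 11 otherwise.

For each $y$ on the arc, monotone convergence gives $\Lambda>1$ and $\eta>0$ with
$$E_{0,y}[\varphi(X_{\zeta_Y});\ \Xi<\Lambda]>(1+\eta)\varphi(y).$$
By Lemma 14(ii) and the portmanteau theorem, this strict inequality persists for nearby $y$, for large $n$, and with $\varphi$ replaced by $\varphi^{p/\alpha}$ for $p$ near $\alpha$.

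Cover the arc by finitely many such neighbourhoods. We can then fix $p<\alpha<p'<1$, constants $\Lambda$ and $\eta$, and one large $n$, such that (11) holds and $\psi=\varphi^{p/\alpha}$ satisfies
$$E_{0,y}\big[\psi(X_{\zeta_Y});\ \Xi<\Lambda|y|\big]\ge(1+\eta)\psi(y)\qquad\text{for all }y\ne0.\tag{12}$$
We work with this $\omega_n$ for the rest of the proof.

**Step 2: a slightly perturbed pair.** Choose a small $y_*\neq0$ in $S$. Start two particles at $0$ and $y_0=y_*$, and drive them with the same $B$.

At the start $t_k$ of stage $k$, one particle is at the corner. The other, called the *leader*, is at $y_k$. The stage ends when the leader hits the corner. If the other particle then has $\psi$-value below $\psi(y_*)$, move it to $y_*$. It becomes the new leader, and its position is $y_{k+1}$.

Let $k_*$ be the first stage during which the leader has radius at least one. From that moment on, let both particles evolve with no further moves.

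On $\{k_*\ge k\}$, the conditional probability of $k_*=k$ given the past at $t_k$ is $\pi(y_k)$. By (11), this is at least $c|y_*|^{p'}$. Hence $Ek_*\le C|y_*|^{-p'}$. Each move has size at most $C|y_*|$, so
$$E[\text{total size of the moves}]\le C|y_*|^{1-p'}\longrightarrow0\quad\text{as }y_*\to0.\tag{13}$$

**Step 3: the particles separate.** Put $\delta=1/\Lambda$, and define
$$a=E\sum_{k\le k_*}\psi(y_k)1_{\{|y_k|\le\delta\}},\qquad
a'=E\sum_{k\le k_*}\pi(y_k)1_{\{|y_k|>\delta\}}=P(|y_{k_*}|>\delta).$$
The number $a$ is finite, since $Ek_*<\infty$.

Suppose $k\le k_*$, $|y_k|\le\delta$, and the event in (12) occurs during stage $k$. Then $k+1\le k_*$ and $|y_{k+1}|<1$. A move can only increase $\psi$. Summing (12) over the stages therefore gives
$$(1+\eta)a\le E\sum_{k\le k_*}\psi(y_k)1_{\{|y_k|<1\}}\le a+Ca',$$
where the last step uses the lower bound in (11). The upper bound in (11) gives
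$$1=E\sum_{k\le k_*}\pi(y_k)\le Ca+a'.$$
Thus $a'\ge c_0>0$, with $c_0$ independent of $y_*$. With probability at least $c_0$, the particles are more than $\delta$ apart at time $t_{k_*}$.

**Step 4: the contradiction.** Let $y_*\to0$. By (13) and Lemma 13(iii), every limit of the pair consists of two solutions from $0$ with the same Brownian motion. By assumption they coincide. So, for each $T$, the maximal distance between the particles on $[0,T]$ tends to zero in probability.

Before $t_{k_*}$, at least one particle has radius less than one. If $t_{k_*}>T$ and the distance stays below one, both particles remain within radius two up to time $T$. By (2) and (13), this has small limiting probability when $T$ is large. Hence $t_{k_*}$ is tight as $y_*\to0$, and the distance at time $t_{k_*}$ tends to zero in probability. This contradicts Step 3.

So pathwise uniqueness from $0$ fails in a neighbourhood of $\omega_0$. By Lemma 14(i), the corner is reached from every point for these parameters. Uniqueness therefore fails from every point. ∎

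### End of the proof of Theorem 2

Section 6 and Theorem 3 prove the equivalence. Part (a) follows from (10). Lemma 11 gives (c), and all of (b) except continuity.

Let $\omega_n\to\omega_0$ within the region $\varepsilon=0$, $\log\beta<m$. Write $\alpha_n$, $K_n$ and $\lambda_n$ for the corresponding objects. Put $\varphi_n=\varphi^{\alpha_n/\alpha}$, where $\varphi$ is the eigenfunction at $\omega_0$. By Lemmas 10 and 14(ii), $K_n\varphi_n/\varphi_n\to\lambda$ uniformly on the arc. The eigenvalue $\lambda_n$ lies between the infimum and the supremum of this ratio. Hence $\lambda_n\to\lambda$. ∎
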